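\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\rd}[1]{[\![#1]\!]}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Macdonald polynomials, plethysm and parabolic Kazhdan-Lusztig polynomials for all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any reduced root system, we prove that the transition matrix between the Weyl characters and the Macdonald polynomials is an ordered product indexed by the positive rational numbers. The factor attached to $k/\ell$ is, up to an explicit diagonal conjugation, the Kazhdan-Lusztig involution of level $\ell$. Conversely, the parabolic Kazhdan-Lusztig polynomials of every level are limits of coefficients on the basis of Macdonald polynomials. In particular, Lecouvey's generalized Hall-Littlewood functions arise from commuting difference operators which deform the power sum plethysm. In type $A$, the factorization is a conjecture of Gorsky and Negu\c{t}, proved by Kononov and Smirnov through the geometry of Hilbert schemes. Our proof is algebraic and independent of the type.
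\end{abstract}

\section{Introduction}

Let $\lambda$ be a dominant weight of a root system $R$. The Macdonald polynomial $P_\lambda$ is a deformation of the Weyl character $s_\lambda$ depending on parameters $q$ and $t$. At $q=0$ one has
\begin{equation*}
s_\lambda=\sum_\mu K_{\lambda,\mu}(t)P_\mu
\end{equation*}
where $K_{\lambda,\mu}$, Lusztig's analogue of weight multiplicity, is an affine Kazhdan-Lusztig polynomial \cite{Lu}.

A much larger family of Kazhdan-Lusztig polynomials comes from the power sum plethysms $\psi_\ell$. Lascoux, Leclerc and Thibon \cite{LLT} quantized $\psi_\ell$ in type $A$, and Leclerc and Thibon \cite{LT} identified the resulting coefficients with parabolic Kazhdan-Lusztig polynomials $P^-$ for the action of level $\ell$ of the affine Weyl group. Lecouvey \cite{Le} then introduced, for the classical groups, the functions
\begin{equation}
G^\ell_\mu(z)=\sum_\lambda P^-_{\mu+\rho,\ell\lambda+\rho}(z)\,s_\lambda ,  \label{G}
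\end{equation}
and showed that the $G^\ell_{\ell\mu}$ interpolate between Weyl characters and Hall-Littlewood functions. The definition makes sense for all root systems and all $\ell$ (see \cite{GH}, \cite{LR}). The polynomials $P^-_{\mu+\rho,\lambda+\rho}$ are the coefficients of a canonical basis, fixed by an involution $\iota_\ell$ of a Fock space with basis $|\lambda\rangle$. They are also the polynomials occurring in Lusztig's character formula for quantum groups at roots of unity.

In type $A$, this family is closely tied to the Macdonald polynomials with both parameters generic. One link is the formula of Haglund, Haiman and Loehr \cite{HHL}, which motivates the problem posed at the end of \cite{Le}. Another uses the Hilbert scheme of points in the plane, whose $K$-theory carries a stable basis for each generic real slope \cite{Ok}. Negu\c{t} \cite{Ne} proved a Pieri rule for these bases in terms of ribbons. Gorsky and Negu\c{t} \cite{GN} conjectured that the change of basis at the slope $k/\ell$ is the Leclerc-Thibon involution $\iota_\ell$, and Kononov and Smirnov \cite{KS} proved this by using elliptic stable envelopes and mirror symmetry. No such variety is available for a general root system. As far as we know, the links established outside type $A$ only involve the level $\ell=1$ or the polynomials $K_{\lambda,\mu}$: see Ion \cite{Ion} for the nonsymmetric Macdonald polynomials at $q=0,\infty$, and \cite{GILL} for the Koornwinder polynomials.

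\bigskip

The purpose of this paper is to establish the link for all levels and all reduced root systems. To simplify, suppose in this introduction that $R$ is simply laced. Write $t=qv^{-2}$ and regard the coefficients of $P_\lambda$ as functions of $q$, the variable $v$ being fixed. For $m\in\mathbb{R}$ set
\begin{equation*}
g_m(\lambda)=q^{-m(\lambda+\rho,\lambda+\rho)/2}\prod_{\alpha>0}v^{\rd{m(\lambda+\rho,\alpha^\vee)}}
\quad\text{where}\quad \rd{z}=\tfrac12(\lfloor z\rfloor+\lceil z\rceil).
\end{equation*}
Let $\cF^m$ be the set of linear combinations $f$ of Weyl characters, with coefficients having no denominator, such that all the $f_\lambda$ in
\begin{equation*}
f=\sum_\lambda f_\lambda\,g_m(\lambda)P_\lambda
\end{equation*}
remain finite at $q=0$ and at $q=\infty$. Our main result (Theorem \ref{th_main}) is the following. If $m=k/\ell$ in lowest terms, then $f\mapsto\sum f_\lambda(0)|\lambda\rangle$ is a bijection from $\cF^m$ onto the Fock space, and
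\begin{equation}
\iota_\ell\Big(\sum_\lambda f_\lambda(0)|\lambda\rangle\Big)=\sum_\lambda\overline{f_\lambda(\infty)}\,|\lambda\rangle   \label{main_intro}
\end{equation}
where $\overline v=v^{-1}$. Thus the Macdonald polynomials determine the parabolic Kazhdan-Lusztig polynomials of all levels at once (Corollary \ref{cor_KL}).

In the other direction, we obtain a basis $s^m_\lambda$ for each real slope $m$. It consists of the Weyl characters for $m=0$ and tends to the Macdonald basis when $m\to+\infty$. This gives a formula for the matrix $S$ expressing the $P_\lambda$ on the $s_\mu$ (Theorem \ref{th_prod}):
\begin{equation}
S=\prod_{k/\ell>0}^{\longrightarrow}D_{k/\ell}\;\mathbf p_\ell(-v^{-1})\,\mathbf p_\ell(-v)^{-1}\,D_{k/\ell}^{-1}.   \label{prod_intro}
\end{equation}
Here $\mathbf p_\ell$ is the matrix of the polynomials $P^-_{\mu+\rho,\lambda+\rho}$ of level $\ell$ and $D_m=\mathrm{diag}(g_m(\lambda))$.

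Finally we construct, for each slope $m=k/\ell$, commuting $q$-difference operators $\Psi^m_\lambda$ which deform the multiplication by $\psi_\ell(s_\lambda)$. The renormalized coefficients of $\Psi^m_\lambda(1)$ on the basis $s^m_\mu$ are exactly those of the functions (\ref{G}), and its renormalized coefficients on the Macdonald basis tend to them (Theorem \ref{th_pleth}). For the classical types, $E_6$ and $E_7$, we identify these operators by means of the projective action of $SL_2(\Z)$ on the double affine Hecke algebra.

The idea of the proof is to replace the exponent of $q$ in $g_m$ by an arbitrary quadratic function with the same leading term. The affine Weyl group permutes these functions. In the limits $q\to0,\infty$, each Demazure-Lusztig operator then becomes either a permutation or a Hecke generator of level $\ell$. Several ingredients have antecedents. The finiteness condition is modelled on the degree condition for stable envelopes \cite{Ok}, and the resulting structure resembles a balanced triple in the sense of Kashiwara \cite{Ka}. Demazure-Lusztig operators twisted by a slope appear for finite flag varieties in \cite{SZZ} and \cite{KW}. The distinction between integral and nonintegral reflections is the one familiar from monodromic Hecke algebras \cite{LY}.

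\bigskip

Section 2 collects the facts we need on alcoves, parabolic modules and Macdonald polynomials. In Section 3 we prove a nonsymmetric version of (\ref{main_intro}). We deduce (\ref{main_intro}) and (\ref{prod_intro}) in Section 4. Section 5 treats the plethysm operators and the functions $G^\ell_\mu$. Section 6 discusses the second family of Macdonald polynomials and a question of positivity.

\section{Background}

\subsection{Root systems and alcoves}

Let $R$ be a reduced irreducible root system of rank $n$ in a Euclidean space $E$, the short roots having squared length $2$. Set $d_\alpha=(\alpha,\alpha)/2$ and $\alpha^\vee=\alpha/d_\alpha$. We denote by $\alpha_1,\ldots,\alpha_n$ the simple roots, by $\vartheta$ the highest short root and by $\rho$ the half sum of the positive roots. The Weyl group is $W$, with signature $\varepsilon$ and longest element $w_0$. The weight lattice is $P$, and the set $P^+$ of dominant weights carries the dominance order $\leq$.

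An \emph{affine root} is a function $a=(\cdot,\alpha^\vee)+r$ on $E$ with $\alpha\in R$ and $r\in\Z$. We call $\alpha$ its direction and set $s_a(\mu)=\mu-a(\mu)\alpha$. The extended affine Weyl group is $\widehat W=\{w\bt_\beta\mid w\in W,\ \beta\in P\}$, where $\bt_\beta$ is the translation by $\beta$. It acts on functions by $(w\phi)(\mu)=\phi(w^{-1}\mu)$. As in \cite{LT} and \cite{Le}, we work with the \emph{antidominant} alcove
\begin{equation*}
\cA=\{a_0>0,\ldots,a_n>0\},\qquad a_0=(\cdot,\vartheta^\vee)+1,\qquad a_i=-(\cdot,\alpha_i^\vee)\quad(i\geq1).
\end{equation*}
Write $s_i=s_{a_i}$ and let $\Omega$ be the stabilizer of $\cA$ in $\widehat W$. Every weight can be reached from some $\pi(0)$, $\pi\in\Omega$, by a sequence of steps
\begin{equation}
\mu\longmapsto s_i\mu\quad\text{with }a_i(\mu)>0.   \label{steps}
\end{equation}
For $\mu\in P$, the positive system
\begin{equation*}
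R_\mu=\{\gamma\in R\mid(\mu-p,\gamma^\vee)>0\}
\end{equation*}
does not depend on the point $p\in\cA$. It is the set of positive roots when $\mu$ is dominant.

\begin{lemma}
\label{lem_R}Let $\alpha$ be the direction of $a_i$. If $a_i(\mu)\neq0$, then $R_{s_i\mu}=s_\alpha R_\mu$. If $a_i(\mu)=0$, then $s_\alpha R_\mu$ is obtained from $R_\mu$ by replacing $-\alpha$ with $\alpha$. For $\pi\in\Omega$, the linear part of $\pi$ sends $R_\mu$ to $R_{\pi\mu}$.
\end{lemma}

\begin{proof}
The set $R_\mu$ records the position of $p$ with respect to the root hyperplanes through $\mu$. We have $s_\alpha(\mu-p)=s_i\mu-s_ip$, and $\{a_i=0\}$ is the only root hyperplane separating $p$ from $s_ip$. If it contains $\mu$, then $(\mu-p,\alpha^\vee)=-a_i(p)<0$. The last assertion holds because $\pi p\in\cA$.
\end{proof}

\subsection{Parabolic modules and Kazhdan-Lusztig polynomials\label{sub_KL}}

Let $v_\alpha$ be indeterminates depending only on the length of $\alpha$. Set $\mathbb A=\Z[v_\alpha^{\pm1/2}]$, with the bar involution $v_\alpha^{1/2}\mapsto v_\alpha^{-1/2}$. We write $v_i$ for the parameter attached to the direction of $a_i$, and $v_w=v_{i_1}\cdots v_{i_r}$ for a reduced word of $w\in W$. By \emph{equal parameters} we mean the case where all the $v_\alpha$ are one indeterminate $v$. Everything stated for general parameters holds in this case too, with the same proof.

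Let $V$ be the free $\mathbb A$-module with basis $(V_\mu)_{\mu\in P}$. The group $\widehat W$ permutes this basis. For an affine root $a$ of direction $\alpha$, define
\begin{equation*}
\bT_aV_\mu=\left\{
\begin{array}{ll}
V_{s_a\mu} & \text{if }a(\mu)>0,\\
v_\alpha V_\mu & \text{if }a(\mu)=0,\\
V_{s_a\mu}+(v_\alpha-v_\alpha^{-1})V_\mu & \text{if }a(\mu)<0.
\end{array}\right.
\end{equation*}
Clearly $w\bT_aw^{-1}=\bT_{wa}$ for $w\in\widehat W$.

Consider a set $\Sigma$ of affine roots which is stable under the $s_a$, $a\in\Sigma$. Let $\cA_\Sigma$ be the chamber of $\Sigma$ containing $\cA$. The \emph{simple roots} of $\Sigma$ are its elements which are positive on $\cA_\Sigma$ and vanish on one of its walls. The corresponding reflections form a Coxeter system, and the corresponding $\bT_a$ make $V$ a direct sum of parabolic modules over its Hecke algebra, one for each weight in the closure of $\cA_\Sigma$. By \cite{De}, there is a unique antilinear involution $\iota_\Sigma$ of $V$ such that
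\begin{equation*}
\iota_\Sigma(V_\mu)=V_\mu\ \text{ for }\mu\in\overline{\cA}_\Sigma,\qquad
\iota_\Sigma\bT_a=\bT_a^{-1}\iota_\Sigma\ \text{ for }a\text{ simple in }\Sigma.
\end{equation*}

\begin{lemma}
\label{lem_iota}We have $\iota_\Sigma(V_0)=V_0$ and $\iota_{\pi\Sigma}\,\pi=\pi\,\iota_\Sigma$ for $\pi\in\Omega$. Moreover
\begin{equation*}
\iota_{s_i\Sigma}\,s_i=s_i\,\iota_\Sigma\ \text{ if }a_i\notin\Sigma,\qquad
\iota_{s_i\Sigma}\,\bT_{a_i}=\bT_{a_i}^{-1}\iota_\Sigma\ \text{ if }a_i\in\Sigma.
\end{equation*}
\end{lemma}

\begin{proof}
We have $0\in\overline{\cA}$ and $\pi\cA_\Sigma=\cA_{\pi\Sigma}$. If $a_i\notin\Sigma$, then $\cA_\Sigma$ contains $s_i\cA$, so that $s_i\cA_\Sigma=\cA_{s_i\Sigma}$. These cases follow by transport of structure. If $a_i\in\Sigma$, then $a_i$ is simple in $\Sigma=s_i\Sigma$.
\end{proof}

For $\ell\geq1$, let $\Sigma_\ell$ be the set of affine roots with constant term in $\ell\Z$. Let $\Sigma_\infty$ be the set of those with constant term $0$. We write $\iota_\ell$ for $\iota_{\Sigma_\ell}$.

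The extended affine Hecke algebra $\widehat H$ has basis $(T_w)_{w\in\widehat W}$. It is generated by $\Omega$ and $T_0,\ldots,T_n$, with $(T_i-v_i)(T_i+v_i^{-1})=0$. Its Bernstein elements $X^\beta$ satisfy $X^\beta=T_{\bt_\beta}$ for $\beta\in P^+$, and the Weyl characters $s_\lambda(X)$ are central. The \emph{action of level $\ell$} of $\widehat H$ on $V$ is given by
\begin{equation*}
T_i\mapsto\bT_{a_i}\ (i\geq1),\qquad T_0\mapsto\bT_{(\cdot,\vartheta^\vee)+\ell},\qquad
w\bt_\beta\mapsto w\bt_{\ell\beta}\ \text{ for }w\bt_\beta\in\Omega .
\end{equation*}

The \emph{Fock space} (see \cite{LT}, \cite{LRS}) is
\begin{equation*}
\cF=\{b\in V\mid \bT_{a_i}b=-v_i^{-1}b\text{ for }i=1,\ldots,n\}.
\end{equation*}
It has the basis $|\lambda\rangle=\sum_{w\in W}\varepsilon(w)v_wV_{w(\lambda+\rho)}$, $\lambda\in P^+$, and it is stable under every $\iota_\ell$. We have
\begin{equation*}
\iota_\ell|\lambda\rangle=\sum_{\mu\leq\lambda}r^\ell_{\mu,\lambda}|\mu\rangle\quad\text{with }r^\ell_{\lambda,\lambda}=1.
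\end{equation*}
If $\ell\geq(\lambda+\rho,\vartheta^\vee)$, and in particular if $\ell=\infty$, then $w_0(\lambda+\rho)\in\overline{\cA}_{\Sigma_\ell}$ and therefore $\iota_\ell|\lambda\rangle=|\lambda\rangle$.

For equal parameters, there is a unique $\iota_\ell$-invariant vector $C^\ell_\lambda$ in $|\lambda\rangle+\sum_\mu v\Z[v]\,|\mu\rangle$, namely
\begin{equation}
C^\ell_\lambda=\sum_{\mu\leq\lambda}P^-_{\mu+\rho,\lambda+\rho}(-v)\,|\mu\rangle .   \label{can}
\end{equation}
The $P^-$ are the parabolic Kazhdan-Lusztig polynomials of level $\ell$ used in \cite{LT} and \cite{Le}. Their coefficients are nonnegative by \cite{KT}. If $\mathbf p_\ell(z)$ is the matrix $(P^-_{\mu+\rho,\lambda+\rho}(z))_{\mu,\lambda}$, the invariance of (\ref{can}) reads
\begin{equation}
(r^\ell_{\mu,\lambda})=\mathbf p_\ell(-v)\,\mathbf p_\ell(-v^{-1})^{-1}.   \label{rp}
\end{equation}
The following result is due to Leclerc and Thibon \cite{LT} in type $A$, and to Lanini and Ram \cite[\S1.2]{LR} in general. It will only be used in Section 5.

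\begin{theorem}
\label{th_LR}For equal parameters and the action of level $\ell$, one has $s_\lambda(X)|0\rangle=C^\ell_{\ell\lambda}$.
\end{theorem}

\subsection{Macdonald polynomials}

Let $\cR$ be the ring of finite sums $\sum_{c\in\mathbb R}b_cq^c$ with $b_c\in\mathbb A$. Let $\mathbb K$ be the ring obtained from $\cR$ by inverting the elements $1-q^cb$, where $c\neq0$ and $b$ is a monomial of $\mathbb A$. Each $u\in\mathbb K$ has an expansion in increasing powers of $q$ and another in decreasing powers, both with coefficients in $\mathbb A$. We write $\val u$ for the lowest exponent of the first and $\deg u$ for the highest exponent of the second, with $\val0=+\infty$ and $\deg0=-\infty$. We say that $u$ is \emph{bounded} if $\deg u\leq0\leq\val u$. In that case $u$ has values $u(0)$ and $u(\infty)$ in $\mathbb A$.

The group algebra $\mathbb K[P]$ has basis $(x^\mu)_{\mu\in P}$. The Macdonald polynomials $P_\lambda$ are the $W$-invariant polynomials which are unitriangular on the $s_\mu$ and orthogonal for the weight
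\begin{equation*}
\prod_{\alpha\in R}\frac{(x^\alpha;q_\alpha)_\infty}{(t_\alpha x^\alpha;q_\alpha)_\infty},\qquad q_\alpha=q^{d_\alpha}.
\end{equation*}
\emph{Throughout the paper we make the change of variables}
\begin{equation*}
t_\alpha=q_\alpha v_\alpha^{-2}.
\end{equation*}
Thus equal parameters means that $t_\alpha/q_\alpha$ is independent of $\alpha$, which is no restriction when $R$ is simply laced. The coefficients of $P_\lambda$ lie in $\mathbb K$. The polynomial $P_\lambda$ equals $s_\lambda$ at $q=t_\alpha=0$, and it is unchanged when $q$ and the $t_\alpha$ are all inverted \cite{Mac}. Hence its coefficients are bounded and
\begin{equation}
P_\lambda|_{q=0}=P_\lambda|_{q=\infty}=s_\lambda .   \label{Plim}
\end{equation}

The algebra $\widehat H$ acts on $\cR[P]$ and $\mathbb K[P]$. The element $X^\beta$ is the multiplication by $x^\beta$, and
\begin{equation*}
T_i=v_is_i+(v_i-v_i^{-1})\frac{1-s_i}{1-x^{-\alpha_i}}\qquad(i\geq1).
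\end{equation*}
Cherednik's commuting operators $Y^\beta$, $\beta\in P$, also preserve $\cR[P]$. We denote by $\mathbb H$ the $\cR$-algebra of operators generated by $\widehat H$ and the $Y^\beta$. This is the double affine Hecke algebra.

The next theorem gathers standard properties of the nonsymmetric Macdonald polynomials. See \cite[\S3.3]{Ch} and \cite{RY} for assertions 1 to 3, and \cite[\S\S5.7--5.8]{Mac} for assertion 4. The symbols $q$, $t_i^{1/2}$, $X_\beta$, $Y_\beta$ of \cite{Ch} are our $q^{-1}$, $v_i$, $X^{-\beta}$, $Y^{-\beta}$. Our $T_0=T_{s_\vartheta}^{-1}X^\vartheta$ is the operator denoted $T_0^\vee$ in \cite{RY}.

\begin{theorem}
\label{th_E}There is a basis $(E_\mu)_{\mu\in P}$ of $\mathbb K[P]$, with $E_0=1$, which has the following properties.
\begin{enumerate}
\item It is triangular on the basis $(x^\mu)$ for a partial order with finite lower sets, in which a dominant weight is the largest element of its $W$-orbit. The coefficient of $x^\mu$ in $E_\mu$ is a monomial of $\mathbb A$, equal to $1$ when $\mu$ is dominant.

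\item $Y^\beta E_\mu=y_\beta(\mu)E_\mu$, where $y_\beta(\mu)=q^{(\beta,\mu)}\prod_{\gamma\in R_\mu}v_\gamma^{-(\beta,\gamma^\vee)}$.

\item $\pi E_\mu=E_{\pi\mu}$ for $\pi\in\Omega$. Write $a_i=(\cdot,\alpha^\vee)+r$. If $a_i(\mu)=0$, then $T_iE_\mu=v_iE_\mu$. If $a_i(\mu)>0$, then
\begin{equation*}
E_{s_i\mu}=\Big(T_i+(v_i-v_i^{-1})\frac{y}{1-y}\Big)E_\mu\quad\text{where }y=q_\alpha^{\,r}\,y_\alpha(\mu).
\end{equation*}

\item Set $\delta=x^\rho\prod_{\alpha>0}(1-v_\alpha^2x^{-\alpha})$. Then $\delta P_\lambda$ is a linear combination of the $E_{w(\lambda+\rho)}$, $w\in W$, and $T_i(\delta P_\lambda)=-v_i^{-1}\delta P_\lambda$ for $i=1,\ldots,n$.
\end{enumerate}
\end{theorem}

\section{Polynomials with bounded coefficients}

\subsection{Quadratic functions}

Fix $m\in\mathbb R$. A \emph{quadratic function of slope $m$} is a function on $E$ of the form
\begin{equation*}
\phi(\mu)=\frac m2(\mu,\mu)+(\xi,\mu)+c\qquad(\xi\in E,\ c\in\mathbb R).
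\end{equation*}
Its gradient is $\dot\phi(\mu)=m\mu+\xi$. The group $\widehat W$ permutes these functions. For $\beta\in P$, we write $\phi+\beta$ instead of $\phi+(\beta,\cdot)$. Given an affine root $a=(\cdot,\alpha^\vee)+r$, set
\begin{equation*}
\langle\phi,a\rangle=(\xi,\alpha^\vee)-mr .
\end{equation*}
This is the constant value of $(\dot\phi,\alpha^\vee)$ on the hyperplane $\{a=0\}$. Hence $\langle w\phi,wa\rangle=\langle\phi,a\rangle$ for $w\in\widehat W$. By evaluating $\dot\phi$ at the midpoint of $\mu$ and $s_a\mu$, we get
\begin{equation}
\phi(\mu)-\phi(s_a\mu)=d_\alpha\,a(\mu)\,\langle\phi,a\rangle .   \label{diff}
\end{equation}
Define
\begin{equation*}
\Sigma(\phi)=\{a\mid\langle\phi,a\rangle\in\Z\}.
\end{equation*}
Then $\Sigma(w\phi)=w\Sigma(\phi)$ and $\Sigma(\phi+\beta+c)=\Sigma(\phi)$ for $\beta\in P$, $c\in\mathbb R$. If $a\in\Sigma(\phi)$, then $s_a\phi$ has the form $\phi+\beta+c$ by (\ref{diff}), so $s_a$ preserves $\Sigma(\phi)$. The involution $\iota_\phi=\iota_{\Sigma(\phi)}$ is therefore defined.

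We renormalize the basis $(E_\mu)$ by setting
\begin{equation}
e^\phi_\mu=g_\phi(\mu)E_\mu\quad\text{where}\quad
g_\phi(\mu)=q^{-\phi(\mu)}\prod_{\gamma\in R_\mu}v_\gamma^{\rd{(\dot\phi(\mu),\gamma^\vee)}} .   \label{gphi}
\end{equation}
Recall that $\rd z=\frac12(\lfloor z\rfloor+\lceil z\rceil)$, so that $\rd{-z}=-\rd z$ and $\rd{z+1}=\rd z+1$.

\begin{lemma}
\label{lem_g}Consider $\beta\in P$, $c\in\mathbb R$ and $\pi\in\Omega$.
\begin{enumerate}
\item $q^{-c}Y^{-\beta}e^\phi_\mu=e_\mu^{\phi+\beta+c}$ and $\pi e^\phi_\mu=e^{\pi\phi}_{\pi\mu}$.
\item If $a_i(\mu)\neq0$, then $g_{s_i\phi}(s_i\mu)=g_\phi(\mu)$.
\item If $a_i(\mu)=0$, then $g_{s_i\phi}(\mu)=v_i^{2\rd z}g_\phi(\mu)$ with $z=\langle\phi,a_i\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the $(\beta,\gamma^\vee)$ are integers, $g_{\phi+\beta}(\mu)=y_\beta(\mu)^{-1}g_\phi(\mu)$. This gives the first identity. For $w\in\widehat W$, the gradient of $w\phi$ at $w\mu$ is the image of $\dot\phi(\mu)$ under the linear part of $w$. The other identities then follow from Lemma \ref{lem_R}. In case 3, the factor $v_i^{\rd{-z}}$ of $g_\phi(\mu)$ is replaced with $v_i^{\rd z}$.
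\end{proof}

\subsection{The spaces $\cV^\phi$ and the operators $T_i$}

Let $\cV^\phi$ be the $\mathbb A$-module of the polynomials $F\in\cR[P]$ such that all the coefficients in $F=\sum_\mu F_\mu e^\phi_\mu$ are bounded. For $F\in\cV^\phi$ define two vectors of $V$:
\begin{equation*}
F(0)=\sum_\mu F_\mu(0)V_\mu,\qquad F(\infty)=\sum_\mu\overline{F_\mu(\infty)}\,V_\mu .
\end{equation*}
Note the bar in the second definition. These vectors depend on $\phi$, and they are always computed in the space in which the polynomial is considered.

\begin{lemma}
\label{lem_key}Suppose that $z=\langle\phi,a_i\rangle$ belongs to $[0,1)$. Then $T_i$ maps $\cV^\phi$ into $\cV^{s_i\phi}$, and for $F\in\cV^\phi$
\begin{equation}
\left\{
\begin{array}{lll}
(T_iF)(0)=s_iF(0), & (T_iF)(\infty)=s_iF(\infty) & \text{if }0<z<1,\\[2pt]
(T_iF)(0)=\bT_{a_i}F(0), & (T_iF)(\infty)=\bT_{a_i}^{-1}F(\infty) & \text{if }z=0.
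\end{array}\right.   \label{limits}
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi'=s_i\phi$ and $v=v_i$, and let $\alpha$ be the direction of $a_i$. The operator $T_i$ preserves $\cR[P]$. So it suffices to examine its matrix from the basis $(e^\phi_\mu)$ to the basis $(e^{\phi'}_\mu)$.

If $a_i(\mu)=0$, Lemma \ref{lem_g} gives $T_ie^\phi_\mu=v^{1-2\rd z}e^{\phi'}_\mu$. The scalar is $1$ for $0<z<1$ and $v$ for $z=0$, as required.

Now suppose $a_i(\mu)>0$. Set $\nu=s_i\mu$, $N=d_\alpha a_i(\mu)>0$ and $\kappa=g_\phi(\mu)/g_\phi(\nu)$. Assertion 3 of Theorem \ref{th_E}, the quadratic relation and Lemma \ref{lem_g} yield
\begin{align}
T_ie^\phi_\mu&=e^{\phi'}_\nu-(v-v^{-1})\frac{\kappa y}{1-y}\,e^{\phi'}_\mu,   \label{m1}\\
T_ie^\phi_\nu&=\frac{(1-v^2y)(1-v^{-2}y)}{(1-y)^2}\,e^{\phi'}_\mu+(v-v^{-1})\frac{\kappa^{-1}}{1-y}\,e^{\phi'}_\nu .   \label{m2}
\end{align}
Up to monomials of $\mathbb A$, we have $y=q^N$ and, by (\ref{diff}), $\kappa=q^{-Nz}$. The first fraction in (\ref{m2}) takes the value $1$ at $0$ and at $\infty$. Moreover
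\begin{equation*}
\val\frac{\kappa y}{1-y}=N(1-z),\quad\deg\frac{\kappa y}{1-y}=-Nz,\quad
\val\frac{\kappa^{-1}}{1-y}=Nz,\quad\deg\frac{\kappa^{-1}}{1-y}=-N(1-z).
\end{equation*}
Hence all the entries are bounded. For $0<z<1$ these two fractions vanish at $0$ and at $\infty$, so both limits exchange $V_\mu$ and $V_\nu$.

For $z=0$ we have $\phi'=\phi$ by (\ref{diff}), and so $\kappa=1$. At $q=0$ we find
\begin{equation*}
V_\mu\mapsto V_\nu,\qquad V_\nu\mapsto V_\mu+(v-v^{-1})V_\nu,
\end{equation*}
which is $\bT_{a_i}$. At $q=\infty$ we find, after applying the bar,
\begin{equation*}
V_\mu\mapsto V_\nu-(v-v^{-1})V_\mu,\qquad V_\nu\mapsto V_\mu,
\end{equation*}
which is $\bT_{a_i}^{-1}$.
\end{proof}

\begin{proposition}
\label{prop_theta}For any $\phi$ and any $i=0,\ldots,n$, there exists $\Theta_i\in\mathbb H$, depending on $\phi$, which maps $\cV^\phi$ into $\cV^{s_i\phi}$. It satisfies the first line of (\ref{limits}) if $a_i\notin\Sigma(\phi)$ and the second line if $a_i\in\Sigma(\phi)$.
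\end{proposition}

\begin{proof}
Every coroot takes the value $1$ on $P$. So we can choose $\beta\in P$ with $\langle\phi+\beta,a_i\rangle\in[0,1)$. This number is $0$ exactly when $a_i\in\Sigma(\phi)$. Write $s_i(\phi+\beta)=s_i\phi+\beta'+c$ with $\beta'\in P$, and set
\begin{equation*}
\Theta_i=q^cY^{\beta'}T_iY^{-\beta}.
\end{equation*}
By Lemma \ref{lem_g}, the maps $Y^{-\beta}:\cV^\phi\to\cV^{\phi+\beta}$ and $q^cY^{\beta'}:\cV^{s_i(\phi+\beta)}\to\cV^{s_i\phi}$ do not change the coefficients $F_\mu$. We conclude by Lemma \ref{lem_key}.
\end{proof}

\subsection{The nonsymmetric theorem}

\begin{theorem}
\label{th_ns}For any quadratic function $\phi$ of real slope, the map $F\mapsto F(0)$ is an isomorphism from $\cV^\phi$ onto $V$, and
\begin{equation}
F(\infty)=\iota_\phi(F(0))\quad\text{for all }F\in\cV^\phi .   \label{good}
\end{equation}
The inverse images of the $V_\mu$ form an $\cR$-basis of $\cR[P]$.
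\end{theorem}

\begin{proof}
Take $F\neq0$ in $\cV^\phi$, and let $\mu$ be maximal such that $F_\mu\neq0$. Since $F\in\cR[P]$, assertion 1 of Theorem \ref{th_E} gives $F_\mu\in\cR$. A bounded element of $\cR$ belongs to $\mathbb A$. Therefore
\begin{equation}
F_\mu=F_\mu(0)=F_\mu(\infty)\neq0\quad\text{for any maximal }\mu\text{ in the support of }F.   \label{top}
\end{equation}
In particular the map is injective.

We claim that for every $\mu\in P$ and \emph{every} $\phi$ of slope $m$, there is an $F\in\cV^\phi$ with $F(0)=V_\mu$ which satisfies (\ref{good}). For $\mu=0$, take $F=e^\phi_0=g_\phi(0)$. The case $\mu=\pi(0)$ follows by applying $\pi$ to $e_0^{\pi^{-1}\phi}$ and using Lemmas \ref{lem_iota} and \ref{lem_g}.

Suppose the claim holds for $\mu$, and let $a_i(\mu)>0$. Given $\phi$, choose a suitable $F\in\cV^{s_i\phi}$ with $F(0)=V_\mu$, and consider $\Theta_iF\in\cV^\phi$. Since $s_iV_\mu=\bT_{a_i}V_\mu=V_{s_i\mu}$, we have $(\Theta_iF)(0)=V_{s_i\mu}$ in both cases of Proposition \ref{prop_theta}. By Lemma \ref{lem_iota},
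\begin{equation*}
(\Theta_iF)(\infty)=\left\{
\begin{array}{ll}
s_i\,\iota_{s_i\phi}(V_\mu)=\iota_\phi(s_iV_\mu) & \text{if }a_i\notin\Sigma(s_i\phi),\\[2pt]
\bT_{a_i}^{-1}\iota_{s_i\phi}(V_\mu)=\iota_\phi(\bT_{a_i}V_\mu) & \text{if }a_i\in\Sigma(s_i\phi).
\end{array}\right.
\end{equation*}
Thus the claim holds for $s_i\mu$, and hence for all weights by (\ref{steps}).

The map is therefore surjective. Both sides of (\ref{good}) are antilinear in $F$ and agree on a basis, so they are equal. Finally, (\ref{top}) shows that the inverse image of $V_\mu$ is $e^\phi_\mu$ plus lower terms. This gives the last assertion.
\end{proof}

\noindent\textbf{Remark: }For $\phi=0$, the theorem says that the $E_\mu$ at $q=0$ and at $q=\infty$ are related by the Kazhdan-Lusztig involution of level $1$. This is the case treated by Ion \cite{Ion}.

\section{From Weyl characters to Macdonald polynomials}

\subsection{The Fock space of slope $m$}

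From now on we take $\phi_m(\mu)=\frac m2(\mu,\mu)$. Let $\ell$ be the denominator of $m$, with $\ell=\infty$ when $m$ is irrational. Then $\Sigma(\phi_m)=\Sigma_\ell$. For $\lambda\in P^+$ set
\begin{equation*}
g_m(\lambda)=g_{\phi_m}(\lambda+\rho)=q^{-m(\lambda+\rho,\lambda+\rho)/2}\prod_{\alpha>0}v_\alpha^{\rd{m(\lambda+\rho,\alpha^\vee)}} .
\end{equation*}
Let $\cF^m$ be the set of the $f\in\cR[P]^W$ such that all the coefficients in $f=\sum_\lambda f_\lambda\,g_m(\lambda)P_\lambda$ are bounded. For $f\in\cF^m$ define
\begin{equation*}
f(0)=\sum_\lambda f_\lambda(0)|\lambda\rangle,\qquad f(\infty)=\sum_\lambda\overline{f_\lambda(\infty)}\,|\lambda\rangle .
\end{equation*}

\begin{theorem}
\label{th_main}For any real number $m$ with denominator $\ell$, the map $f\mapsto f(0)$ is an isomorphism from $\cF^m$ onto the Fock space $\cF$, and
\begin{equation*}
f(\infty)=\iota_\ell(f(0))\quad\text{for all }f\in\cF^m .
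\end{equation*}
\end{theorem}

\begin{proof}
Write $\phi=\phi_m$. For $i\geq1$ we have $\langle\phi,a_i\rangle=0$, so (\ref{m1}) and (\ref{m2}) hold with $\phi'=\phi$ and $\kappa=1$. Say that $F=\sum F_\mu e^\phi_\mu\in\mathbb K[P]$ is antisymmetric if $T_iF=-v_i^{-1}F$ for $i=1,\ldots,n$. For such an $F$ we have $F_\mu=0$ when $a_i(\mu)=0$. When $a_i(\mu)>0$, the coefficient of $e^\phi_{s_i\mu}$ in $T_iF$ gives
\begin{equation}
F_\mu=-\frac{v_i-v_i^{-1}y}{1-y}\,F_{s_i\mu}.   \label{anti}
\end{equation}
Hence $F$ is supported on the regular $W$-orbits, and it is determined by the $F_{\lambda+\rho}$, $\lambda\in P^+$.

By Theorem \ref{th_E}, $\delta P_\lambda$ is antisymmetric and supported on the orbit of $\lambda+\rho$. Its coefficient on $E_{\lambda+\rho}$ is its coefficient on $x^{\lambda+\rho}$, which is $1$. So the antisymmetric polynomials are exactly the
\begin{equation*}
F=\delta f\quad\text{with}\quad f=\sum_\lambda f_\lambda\,g_m(\lambda)P_\lambda,\qquad f_\lambda=F_{\lambda+\rho}.
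\end{equation*}
The leading coefficient of $\delta$ is $1$, so $F\in\cR[P]$ if and only if $f\in\cR[P]$. The factor multiplying $F_{s_i\mu}$ in (\ref{anti}) is bounded, with values $-v_i$ at $0$ and $-v_i^{-1}$ at $\infty$. It follows that $F\in\cV^\phi$ if and only if $f\in\cF^m$, and that in this case $F(0)=f(0)$ and $F(\infty)=f(\infty)$.

By Lemma \ref{lem_key}, the isomorphism $\cV^\phi\to V$ of Theorem \ref{th_ns} carries $T_i$ to $\bT_{a_i}$ for $i\geq1$. It therefore maps the antisymmetric elements of $\cV^\phi$ onto $\cF$. The formula for $f(\infty)$ is (\ref{good}).
\end{proof}

The $P_\lambda$ are unitriangular on the $s_\mu$. So the argument giving (\ref{top}) applies to $f\in\cF^m$ and the dominance order.

\begin{corollary}
\label{cor_KL}Suppose the parameters are equal, and let $m$ be any rational number with denominator $\ell$. For each $\lambda\in P^+$ there is a unique $f\in\cF^m$ such that $f_\lambda=1$ and
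\begin{equation*}
f_\mu(0)\in v\Z[v],\qquad f_\mu(\infty)\in v^{-1}\Z[v^{-1}]\qquad\text{for }\mu\neq\lambda .
\end{equation*}
Its limits are the parabolic Kazhdan-Lusztig polynomials of level $\ell$:
\begin{equation*}
f_\mu(0)=P^-_{\mu+\rho,\lambda+\rho}(-v),\qquad f_\mu(\infty)=P^-_{\mu+\rho,\lambda+\rho}(-v^{-1}).
\end{equation*}
\end{corollary}

\begin{proof}
Take the element $f$ with $f(0)=C^\ell_\lambda$. Then $f(\infty)=C^\ell_\lambda$ by Theorem \ref{th_main}. By (\ref{top}), $f$ is supported on the $\mu\leq\lambda$ and $f_\lambda=1$. If two solutions were distinct, (\ref{top}) applied to their difference would give a nonzero element of $v\Z[v]\cap v^{-1}\Z[v^{-1}]$.
\end{proof}

\subsection{The bases $s^m_\lambda$ and their discontinuities}

For dominant weights $\mu<\lambda$, the number
\begin{equation*}
c_{\lambda,\mu}=\tfrac12(\lambda+\rho,\lambda+\rho)-\tfrac12(\mu+\rho,\mu+\rho)
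\end{equation*}
is a positive integer. Up to a monomial of $\mathbb A$, we have $g_m(\mu)/g_m(\lambda)=q^{mc_{\lambda,\mu}}$. Define a unitriangular matrix $A^m$ by
\begin{equation}
A^m_{\mu,\lambda}=\overline{r^\ell_{\mu,\lambda}}\;\frac{g_m(\mu)}{g_m(\lambda)},   \label{A}
\end{equation}
where $\ell$ is the denominator of $m$. It is the identity when $m$ is irrational.

\begin{theorem}
\label{th_wall}Consider $\lambda\in P^+$.
\begin{enumerate}
\item For each $m\in\mathbb R$, there is a unique linear combination $s^m_\lambda$ of Weyl characters, with coefficients in $\Z[q^{\pm1},t_\alpha^{\pm1}]$, such that
\begin{equation}
s^m_\lambda=P_\lambda+\sum_{\mu<\lambda}u_\mu P_\mu\quad\text{with}\quad\deg u_\mu\leq m\,c_{\lambda,\mu}<\val u_\mu .   \label{window}
\end{equation}
\item We have $s^0_\lambda=s_\lambda$, and $s^m_\lambda$ tends to $P_\lambda$ in the $q$-adic topology when $m\to+\infty$.
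\item For $\eta>0$ small enough,
\begin{equation*}
s^{m+\eta}_\lambda=s^m_\lambda=\sum_{\mu\leq\lambda}A^m_{\mu,\lambda}\,s^{m-\eta}_\mu .
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{proof}
$1:$ Let $f\in\cF^m$ be such that $f(0)=|\lambda\rangle$, and set $s^m_\lambda=f/g_m(\lambda)$. By (\ref{top}), $f$ is supported on the $\mu\leq\lambda$ and $f_\lambda=1$. We have $f_\mu=u_\mu g_m(\lambda)/g_m(\mu)$. So the inequalities in (\ref{window}) say precisely that $f_\mu$ is bounded and vanishes at $0$. This proves existence and uniqueness among the polynomials with coefficients in $\cR$.

The ring $\cR$ is free over $\cR_0=\Z[q^{\pm1},t_\alpha^{\pm1}]$, with a basis of monomials containing $1$. The expansions of the coefficients of the $P_\mu$ only involve monomials of $\cR_0$. Hence the component of $s^m_\lambda$ on $1$ also satisfies (\ref{window}). By uniqueness it equals $s^m_\lambda$.

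$2:$ By (\ref{Plim}), $s_\lambda$ satisfies (\ref{window}) for $m=0$. The limit follows from $\val u_\mu>mc_{\lambda,\mu}$.

$3:$ The inequalities (\ref{window}) remain true when $m$ increases slightly, so $s^{m+\eta}_\lambda=s^m_\lambda$. Now let $f'\in\cF^m$ be such that $f'(0)=\iota_\ell|\lambda\rangle$. Theorem \ref{th_main} gives $f'(\infty)=|\lambda\rangle$. As above, $f'/g_m(\lambda)=P_\lambda+\sum_{\mu<\lambda}u'_\mu P_\mu$, but this time
\begin{equation*}
\deg u'_\mu<m\,c_{\lambda,\mu}\leq\val u'_\mu .
\end{equation*}
Hence $f'/g_m(\lambda)=s^{m-\eta}_\lambda$. By expanding $f'(0)$ on the basis $|\mu\rangle$, we obtain
\begin{equation*}
g_m(\lambda)\,s^{m-\eta}_\lambda=\sum_{\mu\leq\lambda}r^\ell_{\mu,\lambda}\,g_m(\mu)\,s^m_\mu .
\end{equation*}
Since $\iota_\ell$ is an antilinear involution, the inverse of the matrix $(r^\ell_{\mu,\lambda})$ is $(\overline{r^\ell_{\mu,\lambda}})$. The result follows.
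\end{proof}

\noindent\textbf{Remarks:}

\noindent$\mathrm{(i):}$ In type $A$, up to normalization and a plethystic substitution, (\ref{window}) is the degree condition satisfied by the stable basis of the Hilbert scheme. Assertion 3 is then the statement conjectured in \cite{GN} and proved in \cite{KS}.

\noindent$\mathrm{(ii):}$ The condition on $\val u_\mu$ alone is easy to satisfy by truncating series. The content of assertion 1 is that the condition on $\deg u_\mu$ can be met at the same time.

\subsection{A product formula}

Let $S$ be the matrix defined by $P_\lambda=\sum_\mu S_{\mu,\lambda}s_\mu$, and set $D_m=\mathrm{diag}(g_m(\lambda))$.

\begin{theorem}
\label{th_prod}With the factors ordered by increasing $m$ from left to right, we have
\begin{equation}
S=\prod_{m\in\mathbb Q_{>0}}^{\longrightarrow}A^m .   \label{prod}
\end{equation}
The $P_\lambda$ are the eigenvectors, with eigenvalues $g_1(\lambda)$, of the operator whose matrix on the Weyl characters is
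\begin{equation}
\Big(\prod_{0<m<1}^{\longrightarrow}A^m\Big)D_1 .   \label{nabla}
\end{equation}
On the weights $\mu\leq\lambda$, only the slopes with denominator $\ell<(\lambda+\rho,\vartheta^\vee)$ contribute, so that (\ref{nabla}) is a finite product. For equal parameters,
\begin{equation*}
A^m=D_m\,\mathbf p_\ell(-v^{-1})\,\mathbf p_\ell(-v)^{-1}D_m^{-1}.
\end{equation*}
\end{theorem}

\begin{proof}
Restrict all the matrices to the dominant weights $\mu\leq\lambda$. These satisfy $(\mu,\vartheta^\vee)\leq(\lambda,\vartheta^\vee)$. By \S\ref{sub_KL}, $A^m$ is thus the identity when $\ell\geq(\lambda+\rho,\vartheta^\vee)$. Let $S^m$ be the matrix of the $s^m_\mu$ on the Weyl characters. By Theorem \ref{th_wall}, $S^m$ is a right continuous step function of $m$ with $S^0=1$, and it is multiplied on the right by $A^m$ at each point $m$. Letting $m\to+\infty$ gives (\ref{prod}).

We have $g_{m+1}=g_mg_1$, hence $A^{m+1}=D_1A^mD_1^{-1}$. By (\ref{Plim}), $s_\lambda$ satisfies (\ref{window}) for small negative $m$ as well, so $A^0=1$ and $A^1=1$. If $B$ denotes the product of the $A^m$ for $0<m<1$, then (\ref{prod}) gives $S=BD_1SD_1^{-1}$. This is the equality $(BD_1)S=SD_1$. The last formula follows from (\ref{rp}) and (\ref{A}).
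\end{proof}

\begin{example}
\label{ex1}Take $R$ of type $A_1$, with fundamental weight $\omega$, and $\lambda=2\omega$. Only the level $\ell=2$ contributes, and $C^2_{2\omega}=|2\omega\rangle-v|0\rangle$. For $m=j+\frac12$ we get
\begin{equation*}
A^m_{0,2\omega}=(v-v^{-1})(q/v)^{2j+1}=(q-t)(qt)^j .
\end{equation*}
The sum over $j\geq0$ gives $P_{2\omega}=s_{2\omega}+\dfrac{q-t}{1-qt}$.
\end{example}

\begin{example}
Take $R$ of type $D_4$ and $\lambda=\vartheta$, the highest weight of the adjoint representation of $SO_8$. The polynomial $P^-_{\rho,\vartheta+\rho}(v)$ equals $v$ for $\ell=6$, equals $2v$ for $\ell=2$, and vanishes otherwise. The slopes $\frac16,\frac12,\frac56$ contribute $q-t$, $2(q-t)t^2$ and $(q-t)t^4$. Moreover $g_1(0)/g_1(\vartheta)=qt^5$. Thus
\begin{equation*}
P_\vartheta=s_\vartheta+\frac{(q-t)(1+2t^2+t^4)}{1-qt^5}.
\end{equation*}
At $q=0$ we recover $K_{\vartheta,0}(t)=t+2t^3+t^5$. The slopes are the exponents of $D_4$ divided by its Coxeter number.
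\end{example}

\section{Plethysm and generalized Hall-Littlewood functions}

In this section $m=k/\ell$ is a rational number in lowest terms and $\phi=\phi_m$.

\subsection{The affine Hecke algebra of slope $m$}

\begin{proposition}
\label{prop_j}There is a unique homomorphism of $\mathbb A$-algebras $j_m:\widehat H\to\mathbb H$ such that each $j_m(h)$ preserves $\cV^\phi$ and
\begin{equation}
(j_m(h)F)(0)=h\cdot F(0)\quad\text{for the action of level }\ell .   \label{j}
\end{equation}
We have $j_m(T_i)=T_i$ for $i\geq1$. At $q=v_\alpha=1$, the operator $j_m(X^\beta)$ is the multiplication by $x^{\ell\beta}$.
\end{proposition}

\begin{proof}
By Theorem \ref{th_ns}, formula (\ref{j}) defines a unique $\cR$-linear action of $\widehat H$ on $\cR[P]$. We have to show that the generators act by elements of $\mathbb H$. For $T_i$ with $i\geq1$, this is Lemma \ref{lem_key}.

Let $w\in W\ltimes\ell P$, and choose a reduced word $w=s_{i_1}\cdots s_{i_r}\pi$ in $\widehat W$. Since $m\ell\in\Z$, we have $w\phi=\phi+\beta+c$ with $\beta\in P$. Therefore
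\begin{equation*}
\Theta_w=q^cY^\beta\,\Theta_{i_1}\cdots\Theta_{i_r}\pi\in\mathbb H
\end{equation*}
preserves $\cV^\phi$. Set $w_j=s_{i_{j+1}}\cdots s_{i_r}\pi$ and $b_j=w_j^{-1}a_{i_j}$. The $b_j$ are the affine roots which are positive on $\cA$ and negative on $w^{-1}\cA$. The factor $\Theta_{i_j}$ acts on $\cV^{w_j\phi}$. It induces $\bT_{a_{i_j}}$ on $V$ if $b_j\in\Sigma_\ell$, and $s_{i_j}$ otherwise.

If $w$ preserves the chamber $\ell\cA$ of $\Sigma_\ell$, then no $b_j$ belongs to $\Sigma_\ell$ and $\Theta_w$ induces the permutation $w$. This realizes the action of $\Omega$.

Now take $w=s_b$ with $b=(\cdot,\vartheta^\vee)+\ell$. Exactly one $b_j$ belongs to $\Sigma_\ell$, namely $b$. For this $j$ we have $w=w_j^{-1}s_{i_j}w_j$, so $s_{i_1}\cdots s_{i_{j-1}}=w_j^{-1}$. Hence $\Theta_w$ induces $w_j^{-1}\bT_{a_{i_j}}w_j=\bT_b$. This realizes $T_0$.

At $q=v_\alpha=1$, the $Y^\beta$ become the identity and $\Theta_w$ becomes $x^\mu\mapsto x^{w\mu}$. The last assertion follows.
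\end{proof}

When $R$ has a minuscule weight, that is outside the types $E_8$, $F_4$ and $G_2$, the homomorphism $j_m$ has a closed form.

\begin{proposition}
\label{prop_word}Let $\omega$ be a minuscule dominant weight and set $\epsilon_j=\lfloor jm\rfloor-\lfloor(j-1)m\rfloor$. Up to a power of $q$,
\begin{equation}
j_m(X^\omega)=X^\omega Y^{-\epsilon_1\omega}\,X^\omega Y^{-\epsilon_2\omega}\cdots X^\omega Y^{-\epsilon_\ell\omega}.   \label{word}
\end{equation}
\end{proposition}

\begin{proof}
For $\theta\in\mathbb R$, write $\cV(\theta)$ for the space attached to $\phi+\theta(\omega,\cdot)$. We ignore additive constants in the quadratic functions, since they only produce powers of $q$. The operator $Y^{-\omega}$ maps $\cV(\theta)$ onto $\cV(\theta+1)$ and induces the identity of $V$.

We have $\bt_\omega=w\pi$ with $w\in W$ and $\pi\in\Omega$, so $X^\omega=T_w\pi$. The affine roots $b_j$ attached to $\bt_\omega$ are the $(\cdot,\gamma^\vee)+1$ with $(\omega,\gamma^\vee)=1$. All of them pair to $\theta-m$ with $\phi+\theta(\omega,\cdot)$. Suppose $0\leq\theta-m<1$. By Lemma \ref{lem_key}, $X^\omega$ then maps $\cV(\theta)$ into $\cV(\theta-m)$. It induces the permutation $\bt_\omega$ if $\theta\neq m$, and $\bT_w\pi$ if $\theta=m$, where $\bT_w$ is the action of $T_w$ on $V$.

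Apply the right-hand side of (\ref{word}) to $\cV(0)$. After the factors numbered $\ell,\ell-1,\ldots,j$, the value of $\theta$ is the fractional part of $(j-1)m$. It vanishes only for $j=1$. So the product preserves $\cV(0)$ and induces
\begin{equation*}
\bT_w\,\pi\,\bt_{(\ell-1)\omega}=\bT_w\,w^{-1}\bt_{\ell\omega}.
\end{equation*}
This is the action of level $\ell$ of $T_w\pi=X^\omega$.
\end{proof}

\noindent\textbf{Remark: }Put $\mathsf X=X^\omega$ and $\mathsf Y=Y^{-\omega}$. Cherednik's automorphisms $\tau_+^{-1}$ and $\tau_-^{-1}$ \cite[\S3.2]{Ch} fix $T_1,\ldots,T_n$. Up to powers of $q$, they send $(\mathsf X,\mathsf Y)$ to $(\mathsf X,\mathsf{XY})$ and $(\mathsf{XY},\mathsf Y)$. For $m\geq0$, (\ref{word}) is the Christoffel word of slope $m$, which is the image of $\mathsf X$ under a composition $\sigma$ of these two substitutions \cite{BLRS}. So $j_m(\pi)$ and $\sigma(\pi)$ agree up to a power of $q$, which must be $1$ because $\pi$ has finite order. When $\Omega\neq\{1\}$, the algebra $\widehat H$ is generated by $\Omega$ and $T_1,\ldots,T_n$. In that case $j_m$ is therefore the restriction of $\sigma$ to $\widehat H$. These automorphisms are the ones used in \cite{Ch2} to define refined invariants of torus knots.

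\subsection{The operators $\Psi^m_\lambda$ and the functions $G^\ell_\mu$}

The element $j_m(s_\lambda(X))$ commutes with $T_1,\ldots,T_n$, so it preserves the antisymmetric polynomials. We can thus define an operator on $\cR[P]^W$ by
\begin{equation*}
\Psi^m_\lambda(f)=\delta^{-1}j_m(s_\lambda(X))(\delta f).
\end{equation*}
The algebra $\mathbb H$ consists of difference-reflection operators, so $\Psi^m_\lambda$ is a $q$-difference operator. For fixed $m$, the $\Psi^m_\lambda$ commute and multiply like the Weyl characters. By Proposition \ref{prop_j}, $\Psi^m_\lambda$ becomes the multiplication by the plethysm $\psi_\ell(s_\lambda)$ at $q=v_\alpha=1$.

Define coefficients $N^m_{\lambda,\mu}\in\mathbb K$ and formal series $G^{[m]}_\mu$ by
\begin{equation*}
\Psi^m_\lambda(1)=\sum_\mu N^m_{\lambda,\mu}\,\frac{g_m(\mu)}{g_m(0)}\,P_\mu,\qquad
G^{[m]}_\mu=\sum_\lambda N^m_{\lambda,\mu}\,s_\lambda .
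\end{equation*}

\begin{theorem}
\label{th_pleth}Let $m=k/\ell$ be in lowest terms.
\begin{enumerate}
\item The matrix of $\Psi^m_\lambda$ on the basis $(g_m(\mu)s^m_\mu)$ equals the matrix of $s_\lambda(X)$ on the basis $(|\mu\rangle)$ for the action of level $\ell$. In particular it depends neither on $q$ nor on $k$.
\item For equal parameters,
\begin{equation*}
\Psi^m_\lambda(1)=\sum_\mu P^-_{\mu+\rho,\ell\lambda+\rho}(-v)\,\frac{g_m(\mu)}{g_m(0)}\,s^m_\mu .
\end{equation*}
\item The $N^m_{\lambda,\mu}$ are bounded. For equal parameters, the limits of $G^{[m]}_\mu$ are the functions (\ref{G}):
\begin{equation*}
G^{[m]}_\mu\big|_{q=0}=G^\ell_\mu(-v),\qquad G^{[m]}_\mu\big|_{q=\infty}=G^\ell_\mu(-v^{-1}).
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop_j} and the proof of Theorem \ref{th_main}, $\Psi^m_\lambda$ preserves $\cF^m$ and $(\Psi^m_\lambda f)(0)=s_\lambda(X)f(0)$. The element $g_m(\mu)s^m_\mu$ is the inverse image of $|\mu\rangle$. This proves 1. Since $s^m_0=1$, the polynomial $f=g_m(0)\Psi^m_\lambda(1)$ belongs to $\cF^m$, and $f_\mu=N^m_{\lambda,\mu}$. For equal parameters, $f(0)=C^\ell_{\ell\lambda}$ by Theorem \ref{th_LR}. Then $f(\infty)=C^\ell_{\ell\lambda}$ by Theorem \ref{th_main}. Assertions 2 and 3 now follow from (\ref{can}).
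\end{proof}

\begin{example}
In type $A_1$, take $m=\frac12$. By Example \ref{ex1}, $s^{1/2}_{2\omega}=s_{2\omega}+q-t$ and $g_m(2\omega)/g_m(0)=v/q$. Hence
\begin{equation*}
\Psi^{1/2}_\omega(1)=\frac vq\,s^{1/2}_{2\omega}-v=\frac vq\,(s_{2\omega}-t),
\end{equation*}
which deforms $\psi_2(s_\omega)=s_{2\omega}-1$.
\end{example}

\noindent\textbf{Remarks:}

\noindent$\mathrm{(i):}$ In type $A$, the matrix in assertion 1 is described by ribbon tableaux \cite{LT}. So this assertion is the analogue, for all types, of the Pieri rule of \cite{Ne}.

\noindent$\mathrm{(ii):}$ The interpretation of $G^\ell_\mu$ by branching coefficients in \cite{Le} excludes the even levels in types $C$ and $D$, as well as the exceptional types. Theorem \ref{th_pleth} has no such restriction.

\section{Further remarks}

\subsection{The second family of Macdonald polynomials}

When $R$ is not simply laced, there is a second family of Macdonald polynomials, for which $q_\alpha=q$ for all $\alpha$. The operators $Y^\beta$ are then indexed by the coweights. In Theorem \ref{th_E}, one replaces $\gamma^\vee$ with $\gamma$ in assertion 2, and $y_\alpha$ with $y_{\alpha^\vee}$ in assertion 3. The proofs of Theorems \ref{th_ns} and \ref{th_main} apply after replacing $\gamma^\vee$ with $\gamma$ in (\ref{gphi}) and multiplying $\langle\phi,a\rangle$ by $d_\alpha$. The set $\Sigma(\phi_{k/\ell})$ then consists of the $(\cdot,\alpha^\vee)+r$ with $r$ divisible by $\ell/\gcd(\ell,d_\alpha)$. These are the hyperplanes of the linkage principle for the quantum group at a root of unity whose square has order $\ell$.

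\subsection{Positivity}

Formula (\ref{prod}) involves signs. It does not provide the combinatorial description of the functions $G^\ell_\mu$ asked for in \cite{Le}, nor a positivity theorem for the Macdonald polynomials. It does single out a natural family for which positivity can be tested. Suppose $R$ is simply laced. For rational $m$, let $L^m_\lambda=f/g_m(\lambda)$, where $f$ is the element of Corollary \ref{cor_KL}. We do not know the answer to the following question.

\begin{problem}
Are the coefficients of
\begin{equation*}
L^m_\lambda\;(t;q)_\infty^{-n}\prod_{\alpha\in R}(tx^\alpha;q)_\infty^{-1}
\end{equation*}
on the Weyl characters nonnegative as series in $q$ and $t$, for all rational $m\geq0$?
\end{problem}

When $m\to+\infty$, $L^m_\lambda$ tends to $P_\lambda$. A positive answer would thus extend the positivity of the Hall-Littlewood functions $Q'_\lambda$ to two parameters.

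\end{document}
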